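\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rn}{\R^N}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ffi}{\varphi}
\newcommand{\lam}{\lambda}
\newcommand{\dirac}{\boldsymbol{\delta}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\be}{\mathbf{e}_1}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\wt}{\widetilde}
\newcommand{\diff}{\,\mathrm{d}}
\newcommand{\jt}{\langle t\rangle}
\let\le=\leqslant
\let\ge=\geqslant
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cost}{cost}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
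\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[Generic scattering for an inhomogeneous NLS]
{Generic global existence and scattering at arbitrary mass
for an $L^2$ critical inhomogeneous NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the focusing $L^2$ critical equation
\[
i\partial_t u+\Delta u+|x|^{-b}|u|^{\frac{4-2b}{N}}u=0,\qquad N\ge2,\quad 0<b<2,
\]
we prove that the initial data whose solutions are global and scatter form an open and
dense subset of $L^2(\rn)$. There is no assumption of size or symmetry. Thus no blow-up
solution is stable in the critical space, although all $H^1$ data of negative energy blow up.
The main tool is a shadowing theorem for approximate solutions, with constants depending only on the mass.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the long time behaviour of generic solutions of the focusing
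inhomogeneous nonlinear Schr\"odinger equation
\begin{equation}\label{inls}
i\partial_t u+\Delta u+|x|^{-b}|u|^{p-1}u=0,\qquad u(0,\cdot)=u_0\in L^2(\rn),
\end{equation}
where $N\ge2$, $0<b<2$ and $p=1+\frac{4-2b}{N}$. The problem is locally well posed in $L^2$, and
$T_+(u_0)$ will denote the forward lifespan. We say that $u$ \emph{scatters forward} if $T_+=\infty$ and
$e^{-it\Delta}u(t)$ has a limit in $L^2$ as $t\to+\infty$, and similarly for negative times.
The flow preserves the \emph{mass} $\|u\|_{L^2}^2$ and, for data in $H^1$, the \emph{energy}
\[
E(u)=\frac12\int|\nabla u|^2\diff x-\frac1{p+1}\int|x|^{-b}|u|^{p+1}\diff x .
\]
From a solution $u$ one obtains the following other solutions:
\begin{enumerate}[label=(\alph*)]
\item $e^{i\gamma}u(t,x)$ for $\gamma\in\R$, and $\bar u(-t,x)$;
\item $u^{\bg}(t,x)=\sigma^{N/2}u(t_0+\sigma^2t,\sigma Ox)$, for
$\bg=(t_0,\sigma,O)\in\R\times(0,\infty)\times SO(N)$;
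\item the pseudo-conformal transforms, defined where $1+\alpha t>0$ by
\[
\mathcal C_\alpha u(t,x)=\frac{e^{i\frac{\alpha|x|^2}{4(1+\alpha t)}}}{(1+\alpha t)^{N/2}}\,
u\Big(\frac t{1+\alpha t},\frac x{1+\alpha t}\Big).
\]
\end{enumerate}
All of them have the same mass as $u$, so $L^2$ is the critical space for~\eqref{inls}.

Let $\psi$ be the ground state, the positive radial $H^1$ solution of
$\Delta\psi-\psi+|x|^{-b}\psi^p=0$. Genoud~\cite{g12} showed that
\begin{equation}\label{posE}
E(u)\ge\frac12\|\nabla u\|_{L^2}^2\Big(1-\big(\|u\|_{L^2}/\|\psi\|_{L^2}\big)^{p-1}\Big),
\qquad u\in H^1(\rn),
\end{equation}
so that $H^1$ solutions with less mass than $\psi$ are global. Combet and Genoud~\cite{cg} proved that the
$H^1$ solutions with the mass of $\psi$ which blow up in finite time all come from $e^{it}\psi$
through the symmetries. For $N\ge3$ and $b<\min\{2,N/2\}$, Liu, Miao and Zheng~\cite{lmz} obtained
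scattering in $L^2$ below the mass of $\psi$, and Liu~\cite{liu} classified the global $H^1$ solutions at this mass when, in addition,
$b>\frac12$.

Above this threshold, blow-up is abundant in the energy space: by a theorem of Cardoso and Farah~\cite{cf}, every
$u_0$ in the open subset $\{E<0\}$ of $H^1$ blows up in finite time. The minimal solutions of~\cite{cg} are
unstable, and it is natural to ask whether any blow-up, at any mass, is stable in the critical topology.
Our main result gives a complete answer.

\begin{theorem}\label{main.thm}
Let $N\ge2$ and $0<b<2$. The set of $u_0\in L^2(\rn)$ for which the solution of~\eqref{inls} is global
and scatters in both time directions is open and dense in $L^2(\rn)$.
\end{theorem}

Openness is a standard consequence of the local theory; the point is density. Every solution which blows up, and
every global solution which does not scatter, can be turned into a scattering solution by an arbitrarily small $L^2$ change
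of its data. By~\cite{cf}, this is false if the change is measured in $H^1$.
The statement is close in spirit to Christodoulou's theorem~\cite{chr} on the instability of naked singularities under
perturbations of low regularity.

The question comes from the homogeneous equation $b=0$, for which the threshold theory is due to
Merle~\cite{m93} and Dodson~\cite{dod}, among others. There, the Bourgain--Wang solutions are unstable~\cite{mrs}, whereas the
log-log blow-up of Merle and Rapha\"el is stable in $H^1$~\cite{mr,ra} and even in $H^s$ for every $s>0$~\cite{cr,mmsz}, in the
dimensions where their spectral property holds. It also survives certain random $L^2$ perturbations, as shown by Fan and Mendelson~\cite{fm}, who
record its stability in $L^2$ as a long-standing open question. All these stability results concern masses close to that of the ground state.
Our proof uses both $b>0$ and $N\ge2$, and we make no claim when $b=0$ or $N=1$. The perturbations that we construct are not radial.

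No description of large blow-up solutions of~\eqref{inls} is available, and we do not use one. The proof has two parts.

The first part is a shadowing theorem (Theorem~\ref{shadow.thm}): an approximate solution whose error is small in a suitable
scale invariant sense is close to an exact solution. In the usual perturbation theory the admissible error depends on a space-time norm of
the approximate solution, which diverges at blow-up. Here it depends only on the mass. We may therefore
push a solution slightly, as close to its blow-up time as we wish, at a small cost in the initial data. The push is delivered by three high frequency beams of small mass, whose
resonant interaction acts as an external force. The iteration which removes the error is a form of convex integration~\cite{ds}, and the
concentration of the beams on thin sheets is borrowed from its intermittent versions~\cite{bv,ms}.
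Creating new modes by nonlinear interaction is a familiar idea in control theory~\cite{sar} and in geometric optics~\cite{cds}.

In the second part we show that small pushes suffice to prevent blow-up. We minimize the concentrated mass plus a large multiple of the total size of the pushes.
This produces a limiting profile which is global and decays at a power rate in space.
A small pseudo-conformal push makes it scatter, and we conclude by induction on the mass.

Section~\ref{local.sec} sets up the local theory, and Section~\ref{ext.sec} contains estimates away from the origin.
The beams are constructed in Section~\ref{beams.sec}, and the shadowing theorem follows in Section~\ref{shadow.sec}.
Sections~\ref{virial.sec} and~\ref{selfsim.sec} give a virial estimate and exclude the self-similar blow-up rate.
Theorem~\ref{main.thm} is proved in Section~\ref{proof.sec}.

\begin{notation}
We write $P=i\partial_t+\Delta$, $f(u)=|x|^{-b}|u|^{p-1}u$, $q=p+1$, $r=2+\frac4N$ and
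$c_0=\frac1q-\frac1r=\frac b{q(N+2)}$. Note that $1<p<3$ and $2<q<r$. The norm of $L^m(\rn)$ is $\|\cdot\|_m$, and $\jt=(1+t^2)^{1/2}$.
We set $\cA_R=\{R\le|x|\le2R\}$, and sums over $R$ are dyadic. We fix a smooth radial function $0\le\chi\le1$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$,
and $\Pi_\Xi$ is the Fourier multiplier with symbol $\chi(k/\Xi)$. The letters $c,C$ stand for positive constants. When they appear as
\emph{exponents}, they depend only on $N$ and $b$.
\end{notation}

\section{Local theory and approximate solutions}\label{local.sec}

For a set $\Omega$ in space-time, let
\[
\|u\|_{X(\Omega)}=\Big(\iint_\Omega|x|^{-b}|u|^q\Big)^{1/q},
\]
and let $X'$ be the dual space for the usual pairing. We write $X(I)$ for $X(I\times\rn)$. By H\"older's inequality,
\begin{equation}\label{lip}
\|f(u+w)-f(u)\|_{X'(\Omega)}\lesssim\big(\|u\|_{X(\Omega)}+\|w\|_{X(\Omega)}\big)^{p-1}\|w\|_{X(\Omega)},
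\end{equation}
and, if $\Omega\subset\{|x|\ge R\}$,
\begin{equation}\label{holder}
\|u\|_{X(\Omega)}\le\Big(\frac{|\Omega|}{R^{N+2}}\Big)^{c_0}\|u\|_{L^r(\Omega)},\qquad
\|F\|_{L^{r'}(\Omega)}\le\Big(\frac{|\Omega|}{R^{N+2}}\Big)^{c_0}\|F\|_{X'(\Omega)}.
\end{equation}
Solutions and forces will be measured, respectively, in
\[
S=L^\infty_tL^2_x\cap L^r_{t,x}\cap X\qquad\text{and}\qquad Y=L^{r'}_{t,x}+\cM ,
\]
where $\cM$ is the space of $L^2(\rn)$-valued measures on $\R$, with the total variation norm. It contains $L^1_tL^2_x$ and the
Dirac masses $\dirac_s\otimes g$, $g\in L^2$. The Strichartz estimates read
\begin{equation}\label{strich}
\|e^{it\Delta}\phi\|_S\lesssim\|\phi\|_2,\qquad
\Big\|\int_{s<t}e^{i(t-s)\Delta}F(s)\diff s\Big\|_S\lesssim\|F\|_{Y+X'} .
\end{equation}
We recall why $X$ may be included (compare~\cite{at}). If $\frac1m=\frac{N-b}{Nq}$, the dispersive estimate between the Lorentz spaces $L^{m',q}$ and $L^{m,q}$ and H\"older's inequality
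show that $|x|^{-b/q}e^{it\Delta}|x|^{-b/q}$ maps $L^{q'}$ to $L^q$ with norm $O(|t|^{-2/q})$. The $TT^*$ argument gives the first bound in~\eqref{strich}.
The second follows by duality, the Christ--Kiselev lemma~\cite{ck} and Minkowski's inequality.

By~\eqref{lip}, \eqref{strich} and the contraction principle, every $u_0\in L^2$ generates a unique maximal solution, continuous in $L^2$ and in $S$ on compact time intervals.
It scatters forward if and only if $\|u\|_{X([0,T_+))}<\infty$. Subdividing time into intervals on which the $X$ norm is small gives the usual stability statement.

\begin{lemma}\label{stab.lem}
Let $u\in X(I)$ be a solution on an interval $I\ni0$. Let $(\phi_n)$ be bounded in $L^2$, with $e^{it\Delta}\phi_n\to0$ in $X(I)$.
For large $n$ the solution $u_n$ with data $u(0)+\phi_n$ exists on $I$, and $u_n-u-e^{it\Delta}\phi_n\to0$ in $S(I)$.
\end{lemma}

In particular the sets $\{T_+>T\}$ and the set of forward scattering data are open in $L^2$. The embedding
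$H^1\subset L^q(|x|^{-b}\diff x)$ is compact~\cite{g12}, so the lemma also applies when $I$ is bounded and $\phi_n\wto0$ in $H^1$.
Since $\|\mathcal C_\alpha u\|_{X([0,\infty))}=\|u\|_{X([0,1/\alpha))}$, we have
\begin{equation}\label{chirp}
T_+(u_0)=\infty\quad\Longrightarrow\quad e^{i\alpha|x|^2/4}u_0\ \text{ scatters forward for every }\alpha>0 .
\end{equation}

Equation~\eqref{inls} is also locally well posed in $H^1$, with conservation of energy, for a time bounded below in terms of the $H^1$ norm~\cite{gs,g12}.
By scaling, if the $H^1$ lifespan $T$ is finite, then
\begin{equation}\label{lower}
\|\nabla u(t)\|_2^2\ge c/(T-t).
\end{equation}
Conservation of energy then gives $\|u\|_{X([0,T))}=\infty$, so the lifespans in $H^1$ and in $L^2$ agree. For $H^1$ solutions of~\eqref{inls} or of $Pu=0$,
and real Lipschitz functions $\eta(x)$, the local conservation of mass yields
\begin{equation}\label{flux}
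\Big|\frac{\mathrm d}{\mathrm dt}\|\eta u(t)\|_2\Big|\le2\|\nabla\eta\|_\infty\|\nabla u(t)\|_2 .
\end{equation}

We now define the size of an error. A \emph{box} of radius $R$ is a set $[t_0,t_0+R^2]\times\cA_R$. Let $\theta\in(0,1)$; its value, which depends only on $N$ and $b$, is fixed in~\eqref{param}.
Implicit multiplicative constants may depend on $\theta$. Put
\[
[F]=\inf\Big\{\sum_j\|F_j\|_Y^\theta\ :\ F=\sum_jF_j,\ \text{each $F_j$ supported in a box}\Big\}.
\]
This quantity is countably subadditive, it does not increase when $F$ is restricted to a time interval, and $\|F\|_Y^\theta\le[F]$.
A \emph{$\delta$-solution} on an interval $I$ is a function $v\in S(I)$ such that $Pv+f(v)=F$ in the interior of $I$, for some $F$ with $[F]<\delta$.
By Duhamel's formula it has one-sided limits in $L^2$ at each time. Finally we set
\[
\|u\|_*=\|u\|_{L^\infty_tL^2_x}+\sup_{B\text{ box}}\|u\|_{L^r(B)},\qquad D_uw=Pw+f(u+w)-f(u).
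\]
Thus $\|u\|_*\le\|u\|_S$, adding $w$ to $u$ adds $D_uw$ to its error, and
\begin{equation}\label{cocycle}
D_u(w+w')=D_uw+D_{u+w}w' .
\end{equation}
All these notions are invariant under the symmetries~(b), which act on forces with the factor $\sigma^{N/2+2}$.

\section{Estimates away from the origin}\label{ext.sec}

We first solve $Pw=F$ by a wave which never comes near the origin. Outgoing frequencies are propagated to the future and incoming ones to the past,
in the manner of Enss~\cite{enss}; see~\cite{liu} for another use of such a splitting for~\eqref{inls}.
Let $B_1=[0,1]\times\cA_1$, and fix $\zeta\in C_0^\infty(\{\frac12<|x|<4\})$ equal to $1$ for $\frac23\le|x|\le3$.

\begin{lemma}\label{param.lem}
Let $F\in Y$ be supported in $B_1$ and let $\Xi\ge1$. There is $w\in S$, supported in $\{|x|\ge\jt/20\}$, such that
$Pw=F-\zeta\Pi_\Xi F+G$ and
\begin{gather*}
\|w\|_S+\|G\|_\cM\lesssim\|F\|_Y,\qquad [G]\lesssim(\Xi^{-1}\|F\|_Y)^\theta,\\
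\|w\|_{X(\R\times\cA_R)}\lesssim(\Xi R)^{-c}\|F\|_Y\quad\text{for all }R>0 .
\end{gather*}
If $F\in L^{r'}$, then $w$ is continuous in $L^2$.
\end{lemma}

\begin{proof}
We may assume that $\|F\|_Y=1$ and that $F$ is supported in $|y-y_0|\le\frac1{100}$, with $y_0\in\cA_1$. Write $1-\chi(k/\Xi)=m_+(k)+m_-(k)$, where $m_\pm$ are symbols of
order $0$, uniformly in $\Xi$, supported where $|k|\ge\Xi$ and $\pm k\cdot y_0\ge-\frac12|k||y_0|$. The function
\[
\wt w(t)=-i\int_{s<t}e^{i(t-s)\Delta}m_+(-i\nabla)F(s)\diff s+i\int_{s>t}e^{i(t-s)\Delta}m_-(-i\nabla)F(s)\diff s
\]
satisfies $P\wt w=F-\Pi_\Xi F$ and $\|\wt w\|_S\lesssim1$. By local smoothing~\cite{cs},
\[
\|e^{it\Delta}m_\pm(-i\nabla)\phi\|_{L^2(\R\times\cA_R)}\lesssim(R/\Xi)^{1/2}\|\phi\|_2 .
\]
Interpolation with the $L^r$ estimate bounds the norm in $X(\R\times\cA_R)$ by $C(\Xi R)^{-b/2q}\|\phi\|_2$. As in~\eqref{strich}, it follows that
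$\|\wt w\|_{X(\R\times\cA_R)}\lesssim(\Xi R)^{-b/2q}$.

The kernels defining $\wt w$ are multiples of $\int e^{i(x-y)\cdot k-i\tau|k|^2}m_\pm(k)\diff k$, where $\tau=t-s$ and $\pm\tau\ge0$.
On the support of $m_\pm$ we have $|y_0+2\tau k|\ge\frac12+|\tau||k|$. Hence, for $|x|\le\jt/10$ and $s\in[0,1]$,
\[
|x-y-2\tau k|\ge\tfrac14(1+|\tau||k|).
\]
Each integration by parts in $k$ gains a factor $|k|^{-1}(1+|\tau||k|)^{-1}$. Therefore $|\wt w|+|\nabla\wt w|\lesssim_l(\Xi\jt)^{-l}$ in this region, for every $l$.

Set $\chi_t=\chi(20x/\jt)$ and $w=(1-\chi_t)\wt w$. As $\chi_tF=0$, the equation holds with
\[
G=\chi_tP\wt w-P(\chi_t\wt w)-(1-\chi_t-\zeta)\Pi_\Xi F .
\]
The commutator is $O((\Xi\jt)^{-l})$ and is supported where $|x|\approx\jt$. The last term is supported in $t\in[0,1]$, $|x|\ge\frac1{20}$, at distance at least $\frac13$
from $\cA_1$. Its restriction to $\cA_R$ is thus $O((\Xi R)^{-l})$ in $\cM$. The bounds on $G$ follow.
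\end{proof}

Away from the origin the equation is subcritical, and the mass alone controls the solution there. Functions defined on a time interval are always extended by zero.

\begin{lemma}\label{ext.lem}
Let $v\in S(I)$ satisfy $\|v\|_{L^\infty_tL^2_x}\le M$ and $Pv+f(v)=F$ in the interior of $I$, with $\|F\|_Y\le1$. Then $\|v\|_*\le A(M)$, a constant depending only on $M$, $N$ and $b$.
\end{lemma}

\begin{proof}
After extension by zero, $\|Pv+f(v)\|_Y\le1+2M$ on $\R$. Let $a(\sigma)$ be the supremum of $\|v\|_{L^r(J\times\cA_R)}$ over $R>0$ and intervals $J$ of length $\sigma R^2$.
This function is nondecreasing and subadditive, and $a(0^+)=0$ because $v\in L^r$. Hence it is continuous.

Let $\sigma\le1$. By symmetry we consider $R=1$ and $J=[0,\sigma]$. Let $H$ be supported in $J\times\cA_1$ with $\|H\|_{L^{r'}}=1$, and let $w$ be given by Lemma~\ref{param.lem} for $H$ and $\Xi=1$.
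Then $\|w\|_S+\|Pw-H\|_\cM\lesssim1$. Integrating the derivative of $\int v\bar w$ over $J$, we find
\[
\Big|\iint v\bar H\Big|\lesssim1+M+\|v\|^p_{X(J\times\{|x|\ge1/20\})} .
\]
By~\eqref{holder}, the last norm is at most $C\sum_{R\ge1/32}(\sigma/R^2)^{c_0}a(\sigma)$. Thus
$a(\sigma)\le C(1+M)+C\sigma^{pc_0}a(\sigma)^p$. By continuity, $a(\sigma_0)\le2C(1+M)$ for some $\sigma_0=\sigma_0(M)>0$, and subadditivity bounds $a(1)$.
\end{proof}

A cone $\{|x|\ge\kappa\jt\}$ meets $\R\times\cA_R$ in a set covered by $O_\kappa(1)$ boxes. If $w$ is supported in this cone and $\|u\|_*+\|w\|_*\le A$,
then~\eqref{lip} and~\eqref{holder} give
\begin{equation}\label{cone}
[f(u+w)-f(u)]\lesssim_{\kappa,A}\sum_{R\ge\kappa/2}\|w\|_{X(\R\times\cA_R)}^\theta .
\end{equation}
We deduce that a rapidly oscillating force is of the form $D_uw$, up to a much smaller remainder. For compactly supported $F$, let $|F|_{\mathrm w}$ be the supremum of $|\langle F,\ffi\rangle|$
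over smooth $\ffi(t,x)$ with $\|\ffi\|_{C^1}\le1$.

\begin{lemma}\label{osc.lem}
Let $u\in S$ with $\|u\|_*\le A$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item Let $F$ be supported in a box of radius $R$, with $\|F\|_Y\le1$, and let $\Xi R\ge1$. There is $w$ with $\|w\|_S\lesssim\|F\|_Y$ and
\[
[D_uw-F]\lesssim_A\big((\Xi R)^{-c}\|F\|_Y+\|\Pi_\Xi F\|_Y\big)^\theta .
\]
\item Let $0<\gamma\le\beta\le1$ and $R\ge2$. Let $F$ be supported in $[-2,2]\times\{\frac14\le|x|\le R\}$, with $\|F\|_Y\le\gamma$ and $|F|_{\mathrm w}\le\beta\gamma$.
There is $w$ with
\[
\|w\|_S\lesssim\gamma/\beta\qquad\text{and}\qquad[D_uw-F]\lesssim_A(R^C\beta^c\gamma)^\theta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
After rescaling, (i) follows from Lemma~\ref{param.lem} and~\eqref{cone}.

For (ii), suppose first that $F$ is supported in $B_1$. Put $\tau=\beta^{1/4}$ and define $\Xi$ by $\Xi^{N+2}=\tau^{-1/2q}$. Let $w_1$ and $G$ be given by Lemma~\ref{param.lem}.
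Then $H=\zeta\Pi_\Xi F$ is a measure in time with values in $W^{2,\infty}$, of total variation $O(\Xi^{N+2}\gamma)$.
Let $H_\tau$ be its mollification in time at scale $\tau$. Testing $F$ against the kernels involved,
\[
|H_\tau|\lesssim\beta\gamma\,\tau^{-2}\Xi^{N+1}\le\tau\gamma .
\]
The function $w_2=-i\int_{-\infty}^t(H-H_\tau)$ is the convolution in time of $H$ with a bounded function supported in $[-\tau,\tau]$. Hence
\[
\|w_2\|_S\lesssim\Xi^{N+2}\gamma\le\gamma/\beta,\qquad
\|w_2\|_X+\|\Delta w_2\|_{L^1_tL^2_x}\lesssim\tau^{1/q}\Xi^{N+2}\gamma=\tau^{1/2q}\gamma .
\]
For $w=w_1+w_2$ we have $Pw-F=G-H_\tau+\Delta w_2$, and~\eqref{cone} gives $[D_uw-F]\lesssim(\beta^c\gamma)^\theta$.

In general, a smooth partition of unity splits $F$ into $O(\log R)$ pieces supported in boxes of radii between $\frac18$ and $R$. Rescaled to $B_1$, each piece satisfies the hypotheses
with $R^C\beta$ in place of $\beta$. If $R^C\beta>1$ we take $w=0$. Otherwise we treat the pieces one after the other, using~\eqref{cocycle}.
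\end{proof}

\section{Forces generated by high frequency beams}\label{beams.sec}

We now show that \emph{every} small force supported in a box is of the form $D_uw$, up to a smaller remainder. The norm of $w$ will be a small positive power of that of the force.

In this section $\eps=\eps_n$ is a given sequence of positive numbers tending to $0$, and the index $n$ is omitted. We call a sequence of forces $F$ \emph{attainable} if, for every
sequence $u$ in $S$ with $\|u\|_*$ bounded, there is a sequence $w$ such that
\[
\|w\|_S+[D_uw-F]=o(\eps^\theta).
\]
By~\eqref{cocycle} and the symmetries, attainability is preserved by sums, by change of sign, and by the action of any sequence of symmetries $\bg$.
Lemma~\ref{osc.lem}(ii), applied with $\beta$ fixed and arbitrarily small, gives the following closure property.
\begin{itemize}
\item[(C)] Suppose that there are constants $C$ and $R$ such that, for every $\beta>0$, one can write $F=F'+F''$, where $F'$ is attainable and, for large $n$,
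$F''$ is supported in $[-2,2]\times\{\frac14\le|x|\le R\}$, $\|F''\|_Y\le C\eps$ and $|F''|_{\mathrm w}\le\beta\eps$. Then $F$ is attainable.
\end{itemize}

Let $(\nu_1,\nu_2,\nu_3)=(1,3,4)$ and $\vartheta_j=\nu_jy-\nu_j^2\sigma$, for $(y,\sigma)\in(\R/2\pi\mathbb Z)^2$. These phases satisfy the resonance relation
$2\vartheta_1-2\vartheta_2+\vartheta_3=0$. For $z\in\mathbb C^3$, let $\cR(z)$ be the mean value in $(y,\sigma)$ of $|Z|^{p-1}Z$, where $Z=\sum z_je^{i\vartheta_j}$.
The function $\cR$ is locally Lipschitz. It vanishes when some $z_j=0$, because a translation in $(y,\sigma)$ shifts the two other phases by $\pi$.
The only integer solution of $\vartheta_1+m_2(\vartheta_2-\vartheta_1)+m_3(\vartheta_3-\vartheta_1)\equiv0$ is $(m_2,m_3)=(-2,1)$. Expanding $(1+\omega)^{\frac{p+1}2}(1+\bar\omega)^{\frac{p-1}2}$ at $\omega=0$, we obtain
\begin{equation}\label{resonance}
\cR(1,z_2,z_3)=\tfrac1{16}(p+1)(p-1)(p-3)\,\bar z_2^2z_3+O(|z_2|^4+|z_3|^4).
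\end{equation}
The coefficient is not zero since $1<p<3$.

Let $\cU=\{|x|<3,\ x_2>\frac12\}$ and $\be=(1,0,\dots,0)$. Given $a_1,a_2,a_3\in C_0^\infty(\cU)$, define
\begin{equation}\label{Psi}
\Psi(x)=|x|^{-b}\int_\R\cR\big(a_1(x-2s\be),a_2(x-6s\be),a_3(x-8s\be)\big)\diff s .
\end{equation}
The integrand vanishes for $|s|\ge3$, and $\Psi$ is a Lipschitz function with compact support in $\{x_2\ge\frac12\}$.

\begin{lemma}\label{beams.lem}
There is a choice of $\theta=\theta(N,b)$ for which $\eps\,\dirac_0\otimes\Psi$ is attainable, whatever $a_1,a_2,a_3\in C_0^\infty(\cU)$.
\end{lemma}

\begin{proof}
We use exponents $1\ll n_1\ll n_2\ll n_3$, chosen in this order and depending only on $N$ and $b$. Define $\lam\to\infty$ and the other parameters by
\begin{equation}\label{param}
\begin{gathered}
d=\lam^{-n_1},\qquad R_0=\lam^{n_2},\qquad\xi=\lam^{n_3},\qquad t_1=R_0/\xi,\\
\eps=\lam^{p-4}/\xi,\qquad\theta=1/(n_3+4).
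\end{gathered}
\end{equation}
Then $\lam^{-1}=o(\eps^\theta)$. We write $K$ for any quantity bounded by $C(\lam/d)^C$, and $K'$ for any quantity bounded by $C(\lam R_0/d)^C$.
Only finitely many such quantities occur, and their exponents depend neither on the $n_i$ nor on the $a_j$.

\medskip
\noindent\emph{Step 1: The beams.}
Fix $0\le\mu_0\in C_0^\infty((0,1))$ with $\int\mu_0^p=1$. Let $\mu$ be the $d$-periodic function of $x_2$ equal to $\lam\mu_0(\lam^4x_2/d)$ on $[0,d]$.
It is supported in parallel sheets which fill at most a fraction $\lam^{-4}$ of space, and the mean value of $\mu^p$ is $\lam^{p-4}=\eps\xi$.
Put $\phi_j=\mu a_j$ and $k_j=\nu_j\xi\be$, so that $\|\phi_j\|_m\lesssim\lam^{1-4/m}$. For $|t|\le t_1$ we set
\[
w=w_1+w_2+w_3,\qquad w_j(t,x)=e^{i(k_j\cdot x-|k_j|^2t)}\phi_j(x-2k_jt).
\]

We describe $w$ for $t\ge t_1$; the case $t\le-t_1$ is symmetric. Let $0\le\eta\le1$ be equal to $1$ for $|x|\le\frac14$ and to $0$ for $|x|\ge\frac12$, with $\eta$ and $\eta^{p-1}$ smooth.
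The functions $\eta_j=\eta\big((x-2k_jt)/(\xi t)\big)$ have disjoint supports. Let $z_j$ solve
\[
Pz_j+\eta_j^{p-1}f(z_j)=0,\qquad z_j(t_1)=w_j(t_1),
\]
and put $w=\sum\eta_jz_j$. By the small data theory, $z_j$ exists for all $t\ge t_1$ and $\|z_j\|_S\lesssim\lam^{-1}$. Since $\eta_j=1$ on $\supp w_j(t_1)$, the function $w$ is continuous in $L^2$.
As $\lam t_1^{1/r}\le\lam^{-1}$, we have
\begin{equation}\label{suppw}
\|w\|_S\lesssim\lam^{-1},\qquad\text{and}\qquad|x|\approx1+\xi|t|\quad\text{on }\supp w .
\end{equation}
So the part of $\supp w$ above $\cA_R$ lasts for a time $O(R/\xi)$ and is covered by $O(1)$ boxes.

Let $L$ be either $\nabla-ik_j$ or $J=x+2it\nabla$. Both commute with $P$, and by gauge invariance
\begin{equation}\label{chain}
\big|L\big(\eta_j^{p-1}f(z)\big)\big|\lesssim\one_{\supp\eta_j}|x|^{-b}|z|^{p-1}(|z|+|Lz|).
\end{equation}
Since $\|Lz_j(t_1)\|_2\le K$, the Picard iterates, and hence $z_j$ itself, satisfy $\|Lz_j\|_S\le K$. If $p>2$, then $N\le3$ and $2<2(p-1)<4$. In that case the Gagliardo--Nirenberg inequality,
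used with the first operator for $|t|\le1$ and with the second for $|t|\ge1$, gives
\begin{equation}\label{GNz}
\big\||z_j(t)|^{p-1}\big\|_2\le K\jt^{-N(p-2)/2}\qquad(p>2).
\end{equation}

\medskip
\noindent\emph{Step 2: The error for $|t|\ge t_1$.}
Because $\eta_j$ is a function of $x/t$,
\begin{equation}\label{comm}
Pw+f(w)=\sum_j\Big(-\frac it\nabla\eta_j\cdot Jz_j+z_j\Delta\eta_j\Big).
\end{equation}
Write $z_j=z^0+z^1$ with $z^0=e^{i(t-t_1)\Delta}z_j(t_1)$, and let $Z^i=(z^i,Jz^i)$. Up to a Galilean transformation, $Z^0$ is the free evolution of
$(\phi_j,(x+2it_1\nabla)\phi_j)$, which is supported in $|x|\le3$. By the Sobolev embedding, $Z^0(t)$ is bounded by $K$ in $L^2\cap L^\infty$. By~\eqref{flux} with the weight $(|x|-3)_+$,
\[
\|Z^0(t)\|_{L^2(\supp\nabla\eta_j)}\le Kt(\xi t)^{-1}.
\]
We also have $\||z_j|^{p-1}Z^0\|_2\le K$. This follows from $|z_j|^{p-1}\le1+|z_j|$ if $p\le2$, and from~\eqref{GNz} otherwise. Thus~\eqref{strich} and~\eqref{chain} give
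\[
\|Z^1\|_{S([t_1,t])}\lesssim\|z_j\|_X^{p-1}\|Z^1\|_{X([t_1,t])}+K\int_{t_1}^t(\xi s)^{-b/2}\diff s ,
\]
where we used $\xi s\ge1$. Absorbing the first term, $\|Z^1(t)\|_2\le Kt(\xi t)^{-b/2}$. Consequently~\eqref{comm} is bounded in $L^2_x$ by $K(\xi|t|)^{-1-b/2}$, and
\[
\big[\one_{|t|>t_1}(Pw+f(w))\big]\lesssim\sum_{R\gtrsim R_0}(K\xi^{-1}R^{-b/2})^\theta\lesssim(K\eps R_0^{-b/2})^\theta=o(\eps^\theta)
\]
if $n_2$ is large compared with $n_1$.

\medskip
\noindent\emph{Step 3: The error for $|t|\le t_1$.}
Here $Pw+f(w)=\mathcal H(\xi t,x,\xi x_1,\xi^2t)$, where
\[
\mathcal H(s,x,y,\sigma)=\sum_je^{i\vartheta_j}\Delta\phi_j(x-2\nu_js\be)+\mu^pf\Big(\sum_je^{i\vartheta_j}a_j(x-2\nu_js\be)\Big).
\]
This function is bounded by $K$ and is $K$-Lipschitz in $(s,x)$. Its mean in $(y,\sigma)$, integrated over $|s|\le R_0$, is $\mu^p\Psi$. If $\|\ffi\|_{C^1}\le1$, then
\begin{align*}
\iint_{|t|\le t_1}(Pw+f(w))\ffi&=\frac1\xi\iint_{|s|\le R_0}\mathcal H(s,x,\xi x_1,\xi s)\,\ffi(s/\xi,x)\diff x\diff s\\
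&=\frac1\xi\int\mu^p\Psi\,\ffi(0,x)\diff x+O(K'\xi^{-2}).
\end{align*}
To see this, replace $\ffi(s/\xi,x)$ by $\ffi(0,x)$, cut the $(s,x_1)$-plane into squares of side $2\pi/\xi$, and freeze the slow variables on each square. Hence
\[
\one_{|t|\le t_1}(Pw+f(w))=\eps\,\dirac_0\otimes\Psi+F_1+F_2,\qquad F_2=\dirac_0\otimes(\xi^{-1}\mu^p-\eps)\Psi,
\]
with $\|F_1\|_Y\le K'\eps$ and $|F_1|_{\mathrm w}\le K'\eps/\xi$.

We apply Lemma~\ref{osc.lem}(ii) to $F_1$ with $\gamma=K'\eps$, $\beta=\xi^{-1/2}$ and $R=9R_0$. The correction has norm at most $K'\xi^{-1/2}$, and the remainder is
$O((K'\xi^{-c}\eps)^\theta)$. So $F_1$ is attainable if $n_3$ is large compared with $n_2$.

The function $\xi^{-1}\mu^p-\eps$ has a primitive in $x_2$ bounded by $2\eps d$. Hence $|F_2|_{\mathrm w}\lesssim\eps d$, while $\|F_2\|_Y\lesssim\lam^4\eps$.
The same lemma, with $\gamma=C\lam^4\eps$, $\beta=d$ and $R$ fixed, gives a correction of norm at most $K\eps$ and a remainder $O((\lam^4d^c\eps)^\theta)$. So $F_2$ is attainable if $n_1$ is large.
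Together with Step~2, this shows that
\begin{equation}\label{self}
Pw+f(w)-\eps\,\dirac_0\otimes\Psi\quad\text{is attainable.}
\end{equation}

\medskip
\noindent\emph{Step 4: Interaction with the background.}
Let $u$ be a sequence with $\|u\|_*$ bounded. As $u$ might be large along the beams, we move it by a random symmetry $\bg=(t_0,\sigma,O)$, uniformly distributed in the
$(1/\log\lam)$-neighbourhood of the identity. Write $\ell$ for any quantity $O((\log\lam)^C)$. Comparing with the average over $|t_0|\le1$, $\frac12\le\sigma\le2$ and $O\in SO(N)$, we get
\[
\Ex|u^\bg(t,x)|^m\le\ell\,|x|^{-N}\int_{|t'|\le1+4|t|}\int_{|x|/2\le|x'|\le2|x|}|u(t',x')|^m\diff x'\diff t' .
\]
For $(t,x)\in\supp w$ the domain of integration is covered by $O(1)$ boxes. Thus
\begin{equation}\label{expect}
\Ex|u^\bg(t,x)|^r\le\ell\,|x|^{-N},\qquad\Ex|u^\bg(t,x)|^2\le\ell\,\jt|x|^{-N}.
\end{equation}
The interaction $\cI=f(u^\bg+w)-f(u^\bg)-f(w)$ satisfies
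\[
|\cI|\lesssim|x|^{-b}\big(|u^\bg|^{p-1}|w|+\one_{p>2}|u^\bg||w|^{p-1}\big).
\]
Since $2(p-1)\le r$, Jensen's inequality and~\eqref{expect} give
\[
\Ex\|\cI(t)\|_{L^2(\cA_R)}\le\ell R^{-b-N(p-1)/r}\|w(t)\|_2+\one_{p>2}\,\ell\,\jt^{1/2}R^{-b-N/2}\big\||w(t)|^{p-1}\big\|_2 .
\]
In the first term, $b+N(p-1)/r=b+(2-b)\frac N{N+2}\ge1+\frac b2$. In the second term $p>2$, so that $b<1$, and for $\jt\lesssim R$ we have
\[
\jt^{\frac12-\frac{N(p-2)}2}R^{-b-\frac N2}=\jt^{b+\frac N2-\frac32}R^{-b-\frac N2}\lesssim R^{-1-b}+R^{-\frac32}\lesssim R^{-1-\frac b2}.
\]
Let $\cI^0_R$ and $\cI^1_R$ be the restrictions of $\cI$ to $\{|t|\le t_1\}\times\cA_R$ and $\{|t|>t_1\}\times\cA_R$.
For $|t|\le t_1$ we have $\|w\|_2+\||w|^{p-1}\|_2\lesssim\lam^{-1}+\lam^{p-3}\lesssim\lam^{2-\nu}\eps\xi$, where $\nu=\min\{1,p-1\}$. For $|t|>t_1$ we use~\eqref{GNz}.
Integrating over a time $O(R/\xi)$,
\[
\Ex\|\cI_R^0\|_{L^1_tL^2_x}\le\ell\,\lam^{2-\nu}\eps R^{-b/2},\qquad\Ex\|\cI^1_R\|_{L^1_tL^2_x}\le K\eps R^{-b/2}.
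\]
We divide these inequalities by their right-hand sides and add them with the weights $R^{-b/4}$, $R\ge\frac14$. This provides one value of $\bg$ such that, for all $R$,
\[
\|\cI_R^0\|_{L^1_tL^2_x}\le\ell\,\lam^{2-\nu}\eps,\qquad\|\cI^1_R\|_{L^1_tL^2_x}\le K\eps R^{-b/4}.
\]
As in Step~2, $[\sum_R\cI^1_R]\lesssim(K\eps R_0^{-b/4})^\theta=o(\eps^\theta)$.

The terms $\cI_R^0$ may be larger than $\eps$, but they are supported in the sheets. The sheets have density $O(\lam^{-4})$ at scale $d$, so Schur's test shows that $\Pi_{1/d}\one_{\supp\mu}$ has norm $O(\lam^{-2})$ on $L^2$. Therefore
\[
\|\Pi_{1/d}\cI_R^0\|_Y\le\ell\,\lam^{-\nu}\eps .
\]
We apply Lemma~\ref{osc.lem}(i) with $\Xi=1/d$ successively to the $O(\log\lam)$ nonzero terms $\cI^0_R$. The total correction is $O(\lam^2\eps)$ in $S$, and the total remainder is at most
\[
C\log\lam\,\big(\ell\,(d^c\lam^2+\lam^{-\nu})\eps\big)^\theta=o(\eps^\theta)
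\]
if $n_1$ is large. Hence $\cI$ is attainable.

\medskip
\noindent\emph{Step 5: Conclusion.}
Since $D_{u^\bg}w=Pw+f(w)+\cI$, Step~4 and~\eqref{self} show that $D_{u^\bg}w-\eps\,\dirac_0\otimes\Psi$ is attainable. Apply $\bg^{-1}$, and let $w'$ be the image of $w$.
As $\bg$ tends to the identity, the difference between $\eps\,\dirac_0\otimes\Psi$ and its image is $O(\eps)$ in $Y$ and $o(\eps)$ for $|\cdot|_{\mathrm w}$, hence attainable by~(C).
Thus $F_3=\eps\,\dirac_0\otimes\Psi-D_uw'$ is attainable. Choose $w''$ with $\|w''\|_S+[D_{u+w'}w''-F_3]=o(\eps^\theta)$. By~\eqref{cocycle} and~\eqref{suppw}, $w'+w''$ has the required properties.
\end{proof}

From now on $\theta$ is given by~\eqref{param}.

\begin{proposition}\label{attain.prop}
Every sequence of forces $F$, each supported in a box and satisfying $\|F\|_Y\le\eps$, is attainable.
\end{proposition}

\begin{proof}
Take $0\le a\in C_0^\infty(\rn)$, $a\not\equiv0$, and $a_2^0=a_3^0=\kappa a$. Take $a_1^0\in C_0^\infty(\rn)$ equal to $1$ on a ball so large that $a_1^0(x-2s\be)=1$ whenever
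$a(x-6s\be)a(x-8s\be)\ne0$. Let $\Psi^0$ be the integral in~\eqref{Psi} for these functions, without the factor $|x|^{-b}$. By~\eqref{resonance} we can fix $\kappa>0$ small so that $\int\Psi^0\ne0$.
Using $a_j=z\,a_j^0((x-x^0)/\rho)$ in Lemma~\ref{beams.lem}, with $z\in\mathbb C$, $x^0\in\cU$ and $\rho$ small, we see that every constant multiple of
\[
\eps\,\dirac_0\otimes|x|^{-b}\Psi^0\big((x-x^0)/\rho\big)
\]
is attainable.

Let $g\in C_0^\infty(\cU)$. The convolutions of $|x|^bg$ with $\rho^{-N}\Psi^0(\cdot/\rho)/\!\int\Psi^0$ converge uniformly to $|x|^bg$ as $\rho\to0$, and each of them is a uniform limit of Riemann sums.
By~(C), $\eps\,\dirac_0\otimes g$ is attainable. Using rotations, a partition of unity and time translations, so is $\eps\,\dirac_s\otimes g$ for every $s$ and every $g\in C_0^\infty(\{\frac12<|x|<3\})$.
Riemann sums in time and~(C) then show that $\eps H$ is attainable for every $H\in C_0^\infty((-2,2)\times\{\frac12<|x|<3\})$.

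Finally let $F$ be as in the statement. By symmetry we may assume that it is supported in $B_1$. Its space-time mollification $F_\beta$ at a small fixed scale $\beta$ satisfies $\|F_\beta\|_Y\le\eps$ and
$|F-F_\beta|_{\mathrm w}\lesssim\beta\eps$. The sequence $F_\beta/\eps$ is precompact in $Y$, so it stays within distance $\beta$ of a finite set of functions $H$ as above. A last application of~(C) ends the proof.
\end{proof}

\section{Shadowing}\label{shadow.sec}

The essential feature of the next result is that $\delta_0$ does not depend on $I$ or on $\|v\|_{X(I)}$.

\begin{theorem}\label{shadow.thm}
For every $M>0$ there is $\delta_0>0$ with the following property. If $\delta\le\delta_0$ and $v$ is a $\delta$-solution on a closed interval $I$ with $\|v\|_{L^\infty_tL^2_x}\le M$,
then there is a solution $u$ of~\eqref{inls} on $I$ such that $\|u-v\|_{S(I)}\le\delta$.
\end{theorem}

\begin{proof}
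Let $A=A(M)+1$, with $A(M)$ from Lemma~\ref{ext.lem}. There is $\eps_0>0$ such that, whenever $u\in S$, $\|u\|_*\le A$ and $F$ is supported in a box with $\|F\|_Y\le\eps_0$, some $w$ satisfies
\begin{equation}\label{step}
\|w\|_S+[D_uw+F]\le\tfrac14\|F\|_Y^\theta .
\end{equation}
Indeed, a sequence of counterexamples with $\|F\|_Y\to0$ would contradict Proposition~\ref{attain.prop}. Let $\delta_0=\min\{1,\eps_0^\theta\}$.

Write the error of $v$ as $\sum F_j$, where each $F_j$ is supported in a box and $\sum\|F_j\|_Y^\theta<\delta$. Choose $l$ with $\sum_{j>l}\|F_j\|_Y^\theta<\delta/4$.
For $j=1,\dots,l$ in turn, let $w_j$ be given by~\eqref{step} for the force $F_j$ and the function $v+w_1+\dots+w_{j-1}$. By~\eqref{cocycle}, $v_1=v+\sum_{j\le l}w_j$ is a
$(\delta/2)$-solution on $I$, and $\|v_1-v\|_S\le\delta/4$.

Repeating the procedure, we obtain $(2^{-k}\delta)$-solutions $v_k$ with $\|v_{k+1}-v_k\|_S\le2^{-k-2}\delta$. All the functions to which~\eqref{step} is applied are within distance $\delta$ of $v$ in $S$, so the bound $\|\cdot\|_*\le A$ persists.
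The sequence $v_k$ converges in $S$, and its errors tend to $0$ in $Y$. By~\eqref{lip}, the limit solves~\eqref{inls} on $I$, and it is continuous in $L^2$ by Duhamel's formula.
\end{proof}

\section{A virial estimate}\label{virial.sec}

For an $H^1$ solution $u$ which blows up at a finite time $T$, we define the \emph{concentrated mass}
\[
m(u)=\lim_{R\downarrow0}\ \limsup_{t\uparrow T}\int_{|x|\le R}|u(t)|^2 .
\]
The following quantitative form of the argument of Cardoso and Farah~\cite{cf} says that negative energy forces a collapse before distant mass can take part in it.

\begin{lemma}\label{virial.lem}
For every $M$ there are $\kappa_0,C>0$ such that, if $\|u_0\|_{H^1}\le M$ and $E(u_0)\le-\kappa$ with $0<\kappa\le\kappa_0$, then $T_+(u_0)<\infty$ and
\[
m(u)\le\int_{|x|\le2\kappa^{-3}}|u_0|^2+C\kappa .
\]
\end{lemma}

\begin{proof}
Let $\Phi\in C^4$ be real, radial and constant near infinity. Put $\Gamma(t)=\int\Phi|u(t)|^2$ and $h=|x|^2-\Phi$. The localized virial identities (see~\cite{cf}) are
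$\Gamma'=2\im\int\bar u\,\nabla\Phi\cdot\nabla u$ and
\begin{multline*}
\Gamma''=16E(u_0)-4\int\nabla^2h(\nabla u,\nabla\bar u)+\int|u|^2\Delta^2h\\
+\int\Big(\frac{2(p-1)}q\Delta h+\frac{4b}q\,\frac{x\cdot\nabla h}{|x|^2}\Big)|x|^{-b}|u|^q .
\end{multline*}
Fix an integer $l\ge4+4/b$. Let $\omega\in C^3([0,\infty))$ be nonincreasing, equal to $1-(s-1)_+^l$ for $s\le\frac32$ and to $0$ for $s\ge2$. Set $\phi(x)=\int_0^{|x|}2s\,\omega(s)\diff s$,
$R=\kappa^{-1}$, $R_1=\kappa^{-3}$ and
\[
\Phi=R^2\phi(x/R)+\gamma R_1^2\chi(x/R_1),\qquad\gamma\in\{0,\gamma_1\},
\]
where $\gamma_1>0$ is fixed so that $\gamma_1\nabla^2\chi\le\mathrm{Id}$. With $\eta=(1-\omega(|x|/R))^{1/2}$ and $a=2-\frac b2$, we have
\[
\nabla^2h\ge\eta^2\,\mathrm{Id},\qquad|\Delta h|+\frac{|\nabla h|}{|x|}\lesssim\eta^{2-2/l}\le\eta^a,\qquad|\nabla\eta|^2+|\Delta^2h|\lesssim R^{-2}.
\]
Define $s$ by $\frac as+\frac{q-a}2=1$. Then $N(\frac12-\frac1s)=\frac{2-b}a<1$, so the inequalities of H\"older and Gagliardo--Nirenberg give
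\[
\int\eta^a|x|^{-b}|u|^q\le R^{-b}\|\eta u\|_s^a\|u\|_2^{q-a}\lesssim_MR^{-b}\big(\|\eta\nabla u\|_2+R^{-1}\big)^{2-b}.
\]
By Young's inequality, $\Gamma''\le16E(u_0)+CR^{-2}\le-\kappa$ if $\kappa_0$ is small.

For $\gamma=0$ this yields $0\le CR^2+CRt-\kappa t^2/2$, so $T_+\lesssim\kappa^{-2}$. For $\gamma=\gamma_1$, the bound $\Gamma(t)\le\Gamma(0)+t\Gamma'(0)$ becomes
\[
\int\chi(x/R_1)|u(t)|^2\le\int\chi(x/R_1)|u_0|^2+C(R/R_1)^2+CT_+/R_1 ,
\]
and the last two terms are $O(\kappa)$.
\end{proof}

\section{Exclusion of the self-similar rate}\label{selfsim.sec}

We need to know that the rate~\eqref{lower} is never attained. For $b=0$ and arbitrary mass this is a theorem of Kwak and Kwon~\cite{kk}. Like them, we combine a pseudo-conformal transformation with unique continuation.
The next lemma is a variant of results of Kenig and Sogge~\cite{ks} and of Ionescu and Kenig~\cite{ik}. We include a proof of the version that we use.

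\begin{lemma}\label{uc.lem}
Let $h\in L^r(\R^{1+N})$ vanish for $t\notin[0,1]$, with $Ph\in L^{r'}(\R^{1+N})$. Suppose that $|Ph|\le W|h|$ in $\{x_1>a\}$, where $W\in L^{\frac{N+2}2}(\R^{1+N})$. Then $h=0$ in $\{x_1>a\}$.
\end{lemma}

\begin{proof}
Call $\beta\ge0$ admissible if $e^{\beta x_1}h\in L^r$ and $e^{\beta x_1}Ph\in L^{r'}$. Thus $0$ is admissible. Given an admissible $\beta$, let $\beta'=\beta+\frac1{1+\beta}$ and
$\omega=\min\{e^{\beta'x_1},Le^{\beta x_1}\}$, with $L>0$. We claim that
\begin{equation}\label{carleman}
\|\omega h\|_{L^r}\le C_0\|\omega Ph\|_{L^{r'}},\qquad C_0=C_0(N).
\end{equation}
Let $\Theta(z)=\pi^{-1/2}\int_{-\infty}^ze^{-s^2}\diff s$. For $F\in C_0^\infty$ and $t\in[0,1]$, define
\[
\widehat{\mathcal GF}(t,k)=-i\int_0^1e^{-i(t-s)k\cdot k}\Big(\one_{t>s}-\Theta\big((1+\beta)(k_1-i\beta)\big)\Big)\hat F(s,k)\diff s .
\]
By a shift of contour, conjugating $\mathcal G$ with $e^{\gamma x_1}$, for $\gamma\in\{\beta,\beta'\}$, replaces $k_1$ by $k_1+i\gamma$ in the symbol. Put $\tau=t-s$ and $y=(1+\beta)k_1$.
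The new symbol is the product of $e^{-i\tau(|k|^2-\gamma^2)}$ and
\[
e^{2\tau\gamma y/(1+\beta)}\big(\one_{\tau>0}-\Theta(y+i\sigma)\big),\qquad\sigma\in\{0,1\}.
\]
Since $|\tau|\le1$ and $\gamma\le1+\beta$, this function of $y$ is bounded and of bounded variation, uniformly in the parameters. It is therefore a multiplier on $L^r$.
By the dispersive estimate and the Hardy--Littlewood--Sobolev inequality, $\mathcal G$ extends to a bounded operator from $e^{-\gamma x_1}L^{r'}$ to $e^{-\gamma x_1}L^r$, uniformly, for both values of $\gamma$.
The two extensions agree on the intersection of their domains, by density.

Next, $h=\mathcal GPh$. Indeed, the Fourier transform in $x$ of $e^{\beta x_1}h$ solves an ordinary differential equation in $t$. As it vanishes for $t<0$, it is given by the term containing $\one_{t>s}$.
As it also vanishes for $t>1$, the term containing $\Theta$ is zero. Splitting $Ph$ according to which of the two weights is the smaller, we obtain~\eqref{carleman}.

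Let now $a'\ge a$ be such that $C_0\|W\one_{h\ne0}\|_{L^{(N+2)/2}(x_1>a')}\le\frac12$. By~\eqref{carleman} and H\"older's inequality,
$\|\omega h\|_{L^r}\le2C_0e^{\beta'a'}\|Ph\|_{L^{r'}}$. Letting $L\to\infty$, we see that $\beta'$ is admissible and that $\|e^{\beta'(x_1-a')}h\|_{L^r}\le2C_0\|Ph\|_{L^{r'}}$.
Iterating, we can let $\beta'\to\infty$, so $h=0$ for $x_1>a'$. This applies to all large $a'$. Moreover, if $h=0$ for $x_1>a''$ with $a''>a$, it applies to some $a'<a''$. The lemma follows.
\end{proof}

\begin{proposition}\label{selfsim.prop}
If an $H^1$ solution $u$ blows up at a finite time $T$, then
\[
\limsup_{t\uparrow T}\,(T-t)\|\nabla u(t)\|_2^2=\infty .
\]
\end{proposition}

\begin{proof}
Suppose not. Take $\rho_n\to0$ and $u_n(t,x)=\rho_n^{N/2}u(T+\rho_n^2t,\rho_nx)$, so that $\|\nabla u_n(t)\|_2\lesssim|t|^{-1/2}$ and $E(u_n)\to0$.
The derivatives $\partial_tu_n$ are bounded in $H^{-1}$, locally uniformly in $t<0$. Along a subsequence, $u_n(t)\wto U(t)$ in $H^1$ for all $t<0$, and $u_n\to U$ in $X$ on compact time intervals.
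Hence $U$ is a solution on $(-\infty,0)$. It is not zero, because $\int|x|^{-b}|u_n(-1)|^q=\frac q2\|\nabla u_n(-1)\|_2^2+o(1)$ is bounded below by~\eqref{lower}.

Let $\mu$ be a vague limit point of the measures $|u(t)|^2\diff x$ as $t\uparrow T$, and let $\eta=(R-||x|-R|)_+$. Integrating~\eqref{flux} up to the blow-up time,
\[
\|\eta u_n(t)\|_2\le\Big(\int\eta(x/\rho_n)^2\diff\mu\Big)^{1/2}+C|t|^{1/2}.
\]
The integral tends to $0$ by dominated convergence. Letting $n\to\infty$ and then $R\to\infty$ gives $\|xU(t)\|_2\lesssim|t|^{1/2}$.
The solution $V=\mathcal C_1U$, defined on $(-1,0)$, therefore satisfies
\begin{equation}\label{Vbounds}
\|xV(t)\|_2\lesssim\big(|t|(1+t)\big)^{1/2},\qquad\|\nabla V(t)\|_2\lesssim\big(|t|(1+t)\big)^{-1/2}.
\end{equation}

Lemma~\ref{ext.lem}, applied on compact subintervals, shows that $\|V\|_*<\infty$. Fix $\kappa>0$ and let $W=|x|^{-b}|V|^{p-1}$. By H\"older's inequality, for $R\ge\kappa/2$,
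\[
\|W\|_{L^{(N+2)/2}((-1,0)\times\cA_R)}+\|f(V)\|_{L^{r'}((-1,0)\times\cA_R)}\lesssim_\kappa R^{-2b/(N+2)},
\]
which is summable in $R$. Let $h=(1-\chi(x/\kappa))V$. By~\eqref{Vbounds}, $h$ tends to $0$ in $L^2$ at both ends of $(-1,0)$, and the terms of $Ph$ containing derivatives of $\chi$ are in $L^{r'}$, since $r'<2$.
Thus $Ph\in L^{r'}(\R^{1+N})$, and $h\in L^r$ by~\eqref{strich}. Lemma~\ref{uc.lem} gives $V=0$ for $x_1>2\kappa$. As $\kappa$ and the direction are arbitrary, $V=0$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{main.thm}}\label{proof.sec}

For $M\ge0$, consider the following statement.
\begin{itemize}
\item[$(\mathrm S_M)$] There is $M'$ such that, for every $u_0\in H^1$ with $\|u_0\|_2^2\le M$ and all $T,\delta>0$, there is a $\delta$-solution $v$ on $[0,T]$ with $v(0^+)=u_0$ and $\|v\|_{L^\infty_tL^2_x}\le M'$.
\end{itemize}
We first reduce the theorem to this statement, and then prove it by induction on $M$.

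\medskip
\noindent\emph{Step 1: Reduction.}
Suppose that $(\mathrm S_M)$ holds for every $M$. Given $u_0\in H^1$, $T>0$ and small $\delta$, Theorem~\ref{shadow.thm} provides a solution $u$ on $[0,T]$ with $\|u(0)-u_0\|_2\le\delta$.
So each of the open sets $\{T_+>T\}$ is dense in $L^2$. By Baire's theorem, $\{T_+=\infty\}$ is dense. Letting $\alpha\to0$ in~\eqref{chirp}, we see that the open set of forward scattering data is dense.
By time reversal, so is the open set of backward scattering data. Their intersection is open and dense, as claimed.

Let $m_0=\|\psi\|_2^2$. Since $(\mathrm S_0)$ is trivial, it remains to show that $(\mathrm S_M)$ implies $(\mathrm S_{M+m_0/2})$. Assume $(\mathrm S_M)$. Fix $u_0\in H^1$ with $\|u_0\|_2^2\le M+m_0/2$, a time $T>0$,
and $\delta\in(0,1)$, small in terms of $M$. We may suppose that $T_+(u_0)<\infty$, since otherwise the solution itself will do.

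\medskip
\noindent\emph{Step 2: An extremal profile.}
For $g\in L^2$ write $[g]=[\dirac_0\otimes g]$. This is invariant under the $L^2$ scaling, and
\begin{equation}\label{jump}
\|g\|_2^\theta\le[g]\le\sum_R\|g\|_{L^2(\cA_R)}^\theta .
\end{equation}
A \emph{chain} is a function $v$ which starts from $u_0$, makes finitely many jumps $g_i\in C_0^\infty(\rn\setminus\{0\})$ at positive times, is an $H^1$ solution between the jumps, and blows up in finite time after the last jump.
We set $\cost(v)=\sum[g_i]$, and $m(v)$ is the concentrated mass of the last piece. The solution with data $u_0$ is a chain of cost zero.

Let $\Lambda=(M+m_0)/\delta$, and let $(v_n)$ be a minimizing sequence for
\[
m(v)+\Lambda\cost(v)
\]
among all chains. The infimum is less than $M+m_0$. We may thus assume that $\cost(v_n)<\delta$, whence $\|v_n(t)\|_2\le\|u_0\|_2+\delta$, and that $m(v_n)$ converges to a limit $m$.

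Let $T_n$ be the blow-up time of $v_n$. By Proposition~\ref{selfsim.prop} there are times $t$, arbitrarily close to $T_n$, with $(T_n-t)\|\nabla v_n(t)\|_2^2\ge2n$.
If $\|\nabla v_n\|_2$ exceeds twice its value at $t$ somewhere in $[t,t+n\|\nabla v_n(t)\|_2^{-2}]$, move to such a time and repeat.
The lengths of the successive intervals add up to at most $\frac23(T_n-t)$, so the process stops, at a time $t_n$. Put
\[
\lam_n=\|\nabla v_n(t_n)\|_2^{-1},\qquad u_n(t,x)=\lam_n^{N/2}v_n(t_n+\lam_n^2t,\lam_nx).
\]
If the initial choice of $t$ is close enough to $T_n$, then $t_n$ is later than the last jump, and
\begin{gather*}
\|\nabla u_n(0)\|_2=1,\qquad\sup_{0\le t\le n}\|\nabla u_n(t)\|_2\le2,\qquad|E(u_n(0))|\le\frac1n,\\
\int_{|x|\le n}|u_n(0)|^2\le m(v_n)+\frac1n .
\end{gather*}
Along a subsequence, $u_n(0)\wto U_0$ in $H^1$. By compactness, $\int|x|^{-b}|U_0|^q=q/2$, so $U_0\ne0$ and $E(U_0)\le0$. With~\eqref{posE}, this gives
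\begin{equation}\label{massU}
m_0\le\|U_0\|_2^2\le m .
\end{equation}
By Lemma~\ref{stab.lem}, the solution $U$ with data $U_0$ satisfies $\|U\|_{X([0,t])}^q=\lim\|u_n\|^q_{X([0,t])}\le Ct$ for all $t<T_+(U_0)$. Hence $T_+(U_0)=\infty$.

\medskip
\noindent\emph{Step 3: Decay of the profile.}
Since $E(U_0)\le0$ and $q>2$, the derivative of $E$ at $U_0$ in the direction $U_0$ is negative. As $N\ge2$, the space $C_0^\infty(\rn\setminus\{0\})$ is dense in $H^1$, so it contains a function $\ffi$ with $E'(U_0)\ffi=-2$.
By weak convergence and compactness,
\[
E(u_n(0)+\kappa\ffi)-E(u_n(0))\longrightarrow E(U_0+\kappa\ffi)-E(U_0)=-2\kappa+o(\kappa).
\]
Thus, for every small $\kappa>0$, we have $E(u_n(0)+\kappa\ffi)\le-\kappa$ when $n$ is large.

Follow $v_n$ up to the time $t_n$, add the rescaled jump $\kappa\ffi$, and continue with the flow. By Lemma~\ref{virial.lem}, this defines a chain $v_n'$ with
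\[
m(v_n')\le\int_{|x|\le2\kappa^{-3}}|u_n(0)|^2+C\kappa,\qquad\cost(v_n')=\cost(v_n)+\kappa^\theta[\ffi].
\]
The sequence $(v_n)$ is minimizing and $u_n(0)\to U_0$ in $L^2_{\mathrm{loc}}$. Letting $n\to\infty$, we obtain
\[
m\le\int_{|x|\le2\kappa^{-3}}|U_0|^2+C\kappa+\Lambda\kappa^\theta[\ffi].
\]
Comparing with~\eqref{massU}, we conclude that
\begin{equation}\label{decay}
\int_{|x|\ge R}|U_0|^2=O(R^{-\theta/3})\qquad\text{as }R\to\infty .
\end{equation}

\medskip
\noindent\emph{Step 4: Ejection of the profile.}
Let $g_\alpha=(e^{i\alpha|x|^2/4}-1)U_0$, for $0<\alpha\le1$. By~\eqref{decay}, $\|g_\alpha\|_{L^2(\cA_R)}\lesssim\min\{\alpha R^2,R^{-\theta/6}\}$. Hence $\sum_R\|g_\alpha\|^\theta_{L^2(\cA_R)}\to0$ as $\alpha\to0$.
By~\eqref{chirp}, $U_0+g_\alpha$ scatters forward, and this property is open in $L^2$. Truncating and regularizing $g_\alpha$, and using~\eqref{jump}, we find $g\in C_0^\infty(\rn\setminus\{0\})$ such that $[g]<\delta$ and the
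solution $V$ with data $U_0+g$ scatters forward.

Choose $\phi$ with $\hat\phi\in C_0^\infty(\rn\setminus\{0\})$, at distance less than $\frac12\sqrt{m_0}$ in $L^2$ from the scattering state of $V$. Choose $\rho>0$ such that $|k|\ge2\rho$ on $\supp\hat\phi$, and set
\[
z(t,x)=\big(1-\chi(x/\rho t)\big)e^{it\Delta}\phi(x),\qquad t\ge1 .
\]
By non-stationary phase, $e^{it\Delta}\phi$ and its gradient decay faster than any power of $t$ in the region $|x|\le2\rho t$. Hence $[\one_{t\ge L}Pz]\to0$ as $L\to\infty$.
Moreover~\eqref{holder} gives $\|z\|_{X([1,\infty)\times\cA_R)}\lesssim R^{-c_0}$, and $\one_{t\ge L}z$ vanishes for $|x|\le\rho L$. By~\eqref{cone}, we can fix $L$ so large that
\begin{equation}\label{packet}
\|V(L)-z(L)\|_2^2\le\frac{m_0}4,\qquad\text{and}\qquad[\one_{t\ge L}D_yz]<\delta\quad\text{whenever }\|y\|_*\le A(M').
\end{equation}

Let $\wt u_n$ be the solution with data $u_n(0)+g$. By Lemma~\ref{stab.lem}, it exists on $[0,L]$ for large $n$, and $\wt u_n(L)\wto V(L)$ in $L^2$. Using~\eqref{massU} and~\eqref{packet},
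\begin{align*}
\|\wt u_n(L)-z(L)\|_2^2&=\|\wt u_n(L)\|_2^2-\|V(L)\|_2^2+\|V(L)-z(L)\|_2^2+o(1)\\
&\le(\|u_0\|_2+2\delta)^2-(\sqrt{m_0}-\delta)^2+\frac{m_0}4+o(1).
\end{align*}
As $\delta$ is small, we can fix $n$ so that the right-hand side is at most $M$.

\medskip
\noindent\emph{Step 5: Conclusion.}
Take $L'>L$ with $t_n+\lam_n^2L'\ge T$. The function $\wt u_n(L)-z(L)$ belongs to $H^1$ and has mass at most $M$. By $(\mathrm S_M)$, it is the initial value of a $\delta$-solution $y$ on $[L,L']$ with $\|y\|_{L^\infty_tL^2_x}\le M'$.
By Lemma~\ref{ext.lem} and~\eqref{packet}, $y+z$ is a $2\delta$-solution on $[L,L']$, and its initial value is $\wt u_n(L)$.

We now undo the scaling and join the three pieces: the chain $v_n$ on $[0,t_n]$, the solution $\wt u_n$, which begins with the jump $g$, and $y+z$.
A jump $g_i$ at time $s$ contributes $i\,\dirac_s\otimes g_i$ to the error. The result is therefore a $4\delta$-solution on $[0,T]$ which starts from $u_0$.
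Its $L^2$ norm is at most $\max\{\|u_0\|_2+2,\,M'+\|\phi\|_2\}$ at all times, and $\|\phi\|_2\le\|u_0\|_2+2+\sqrt{m_0}$, so it is bounded in terms of $M$ alone.
Since $\delta$ can be taken arbitrarily small, $(\mathrm S_{M+m_0/2})$ holds. This completes the induction and the proof of Theorem~\ref{main.thm}.\hfill$\Box$

\end{document}
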